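\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\sys}{\mathrm{sys}}

\begin{document}

\title{The systoles of closed hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

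\begin{abstract}
We show that a positive real number is the systole of a closed hyperbolic $3$-manifold if and only if its exponential is algebraic. We deduce this by showing that every Schottky group with algebraic entries is contained in a cocompact lattice of $\PSL_2(\C)$. In particular, every number field is contained in the invariant trace field of a closed hyperbolic $3$-manifold.
\end{abstract}

\maketitle

For a closed hyperbolic manifold $M$, let $\sys(M)$ denote its \emph{systole}, the least length of a closed geodesic. Surfaces attain every positive systole. In dimension $n\geq 3$, local rigidity forces $e^{\sys(M)}$ to be algebraic, and one may ask which algebraic numbers arise. Douba and Huang \cite{DH} proved that in each dimension the systoles are dense in $(0,+\infty)$ and include the logarithms of all Salem numbers. We answer the question completely for $n=3$.

\begin{theorem}\label{thm:systoles}
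The set of systoles of closed hyperbolic $3$-manifolds is
\[\{\log\lambda : \lambda>1 \text{ is a real algebraic number}\}.\]
Moreover, for every algebraic $\omega\in\C$ with $|\omega|>1$, some closed orientable hyperbolic $3$-manifold has a shortest closed geodesic of complex length $\log\omega$.
\end{theorem}

The manifolds of \cite{DH} come from arithmetic ones through Agol's inbreeding construction \cite{Agol06}, as developed by Belolipetsky--Thomson \cite{BT} and Bergeron--Haglund--Wise \cite{BHW}. That construction works in every dimension, but it restricts the Galois conjugates of $e^{\sys(M)}$ (see Remark~\ref{rem:higher}). Our method imposes no such restriction, but it is confined to dimension $3$.

We obtain Theorem~\ref{thm:systoles} from the cyclic case of an embedding theorem. A \emph{Schottky group} is a group generated by M\"obius transformations $\delta_1,\dots,\delta_k$ for which there are $2k$ disjoint closed Jordan domains $J_i^{\pm}$ such that $\delta_i$ maps the interior of $J_i^+$ onto the exterior of $J_i^-$.

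\begin{theorem}\label{thm:schottky}
A Schottky group is contained in a cocompact lattice of $\PSL_2(\C)$ if and only if it is conjugate into $\PSL_2(\overline{\Q})$.
\end{theorem}

Brooks \cite{Brooks} showed that a convex cocompact Kleinian group becomes a subgroup of a cocompact lattice after an arbitrarily small deformation. Theorem~\ref{thm:schottky} identifies the Schottky groups for which no deformation is needed. Neumann \cite{Neumann} conjectured that every non-real number field is the invariant trace field of a hyperbolic $3$-manifold. We obtain this with containment in place of equality.

\begin{corollary}
Every number field in $\C$ is contained in the invariant trace field of a closed hyperbolic $3$-manifold.
\end{corollary}

\begin{proof}
Write the field as $\Q(\beta)$ with $\operatorname{Re}\beta>4$, and solve $\omega+2+\omega^{-1}=\beta$ with $|\omega|>1$. Theorem~\ref{thm:systoles} gives a closed manifold whose fundamental group has an element of squared trace $\beta$.
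\end{proof}

The following remark describes the plan of the proof of Theorem~\ref{thm:schottky}.

\begin{remark}
Finitely many round disks, pairwise disjoint or orthogonal, determine a right-angled polyhedron in $\Hyp^3$. Its ends are the gaps between the disks, which we arrange to be surrounded by closed chains of disks. Two such pieces can be joined when the inside of a chain is a gap of one and the outside is a gap of the other. A finite collection of pieces whose gaps can be matched in pairs gives a cocompact lattice, so we must solve a system of linear equations in nonnegative integers. Arithmetic makes this system finite-dimensional. If it had no solution involving a given piece, there would be a linear functional that is nonnegative on all pieces and positive on some piece $T$. We exclude this by building handlebodies whose volume is much larger than their boundary, and which contain copies of $T$ with a definite density.

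Several ingredients are borrowed. Filling the conformal boundary with circles is Brooks's idea \cite{Brooks}, and Neumann \cite{Neumann} proposed searching for $3$-manifolds inside arithmetic quotients of products. Our copies of $T$ form a cut-and-project set (see \cite{BH}), and are kept apart by an integrality argument like that of \cite{BT}. We make them periodic by Bowen's method \cite{Bowen}, which Lackenby--Long--Reid \cite{LLR} applied to Schottky groups with small Cheeger constant. Linear gluing equations play a similar role in \cite{Agol13} and \cite{KM}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:systoles}, assuming Theorem \ref{thm:schottky}]
A cocompact lattice of $\PSL_2(\C)$ is conjugate into $\PSL_2(k)$ for some number field $k$ \cite[Ch.~3]{MR}. Hence the exponential of the length of any closed geodesic is algebraic. For nonorientable manifolds, pass to the double cover.

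Conversely, the map $\gamma(z)=\omega z$ generates a Schottky group, so it lies in a cocompact lattice $\Lambda$. Only finitely many conjugacy classes of $\Lambda$ consist of nontrivial elements that are elliptic or have translation length less than $\log|\omega|$. Let $\delta$ represent one of them. Its multiplier $\mu$ is not an integer power of $\omega$. Conjugate $\Lambda$ into $\PSL_2(k)$, where $k$ contains $\omega$ and $\mu$.

A theorem of Corrales-Rodrig\'a\~nez and Schoof \cite[Thm.~1]{CS} says that if, for almost all primes $\mathfrak p$ of $k$ and all $j\geq1$, the congruence $\omega^j\equiv1$ modulo $\mathfrak p$ implies $\mu^j\equiv 1$, then $\mu$ is a power of $\omega$. So there are infinitely many primes modulo which $\mu\notin\langle\omega\rangle$, and we choose one at which $\Lambda$ can be reduced. Comparing squared traces, we see that the reduction of $\delta$ is not conjugate to a power of the reduction of $\gamma$. The preimage of the cyclic group generated by the latter therefore has finite index in $\Lambda$ and contains $\gamma$ but no conjugate of $\delta$. The intersection of these finitely many subgroups is a torsion-free cocompact lattice in which $\gamma$ has least translation length.
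\end{proof}

We now prepare the proof of Theorem~\ref{thm:schottky}. Fix a number field $K\subset\R$ containing $\sqrt[3]{2}$, and put $L=K(i)$. The group $\Gamma=\SL_2(\cO_L)$ is a lattice in $\SL_2(L\otimes\R)=G\times G'$, where $G=\SL_2(\C)$ corresponds to the given embedding of $L$ and $G'$ is a product of copies of $\SL_2(\C)$. We regard $\Gamma$ as a dense subgroup of $G$, acting on $\Hyp^3$ and on $S^2=\C\cup\{\infty\}$, and write $\gamma'$ for the component of $\gamma$ in $G'$. Distances in $G$ refer to a left-invariant Riemannian metric. Let $o$ be the point $(0,1)$ of the upper half-space, and let $\DD_r=\{|z|<r\}$.

The Hermitian forms $v$ on $L^2$ make up a $4$-dimensional $K$-vector space, with the invariant forms $f(v)=-\det v$ and $b(v,w)=f(v+w)-f(v)-f(w)$. If $f(v)>0$, then $\{v\geq0\}$ is a closed round disk in $S^2$, whose boundary spans a plane in $\Hyp^3$. The number $|b(v,w)|/(2\sqrt{f(v)f(w)})$ is the cosine of the angle, or the hyperbolic cosine of the distance, between two such planes.

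Call $v$ and its disk \emph{admissible} if $v$ has entries in $\cO_L$, if $f(v)>0$, and if $v(\xi)\neq0$ for all nonzero $\xi\in L^2$. The last condition says that $f(v)$ is not a norm from $L$, or equivalently that $v^\perp$ contains no nonzero $f$-isotropic vector. The stabilizer $\mathrm{SU}(v)$ is a $K$-form of $\SL_2$, so the stabilizer of $v$ in $G'$ is connected. Since $K$ has a complex place, strong approximation \cite[Ch.~7]{PR} shows that the stabilizer of $v$ in $\Gamma$ is dense in its stabilizer in $G$. A \emph{stock} is a finite union $\cV$ of $\Gamma$-orbits of admissible forms that is closed under $v\mapsto -v$. We do not distinguish between its elements and their disks.

We will need to round points of $G\times G'$ to $\Gamma$, although $\Gamma$ is not cocompact. For $\xi\in L^2\smallsetminus\{0\}$, let $N(\xi)$ be the norm of the fractional ideal generated by its coordinates. For $x\in G\times G'$, put
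\[\mu_\xi(x)=N(\xi)^{-1}\prod_\sigma|x_\sigma^{-1}\xi^\sigma|^2,\]
where $\sigma$ runs over the infinite places of $L$. This depends only on the line $L\xi$. Let $X_\delta$ be the set of $x$ with $\mu_\xi(x)\geq\delta$ for all $\xi$. Then $\Gamma\subset X_1$, and $\Gamma\backslash X_\delta$ is compact for each $\delta>0$ by Mahler's criterion.

\begin{lemma}\label{lem:section}
There is a Borel map $s\colon G\times G'\to\Gamma$, with $s(\gamma x)=\gamma s(x)$ for $\gamma\in\Gamma$, that has the following properties for every $\delta>0$ and every stock $\cV$.
\begin{enumerate}
\item[(a)] The elements $g^{-1}s(g,y)$ are bounded in $G$, and the elements $x^{-1}s(x)$ with $x\in X_\delta$ are bounded in $G\times G'$.
\item[(b)] The element $s(x)^{-1}s(x_1)$ takes finitely many values when $x^{-1}x_1$ lies in a given compact set and either $x\in X_\delta$ or $x,x_1$ have the same component in $G'$.
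\item[(c)] The form $s(x)^{-1}v$ takes finitely many values when $v\in\cV$ and $x^{-1}v$ is bounded, at all infinite places, by a given constant.
\end{enumerate}
\end{lemma}

\begin{proof}
For independent $\xi,\eta$ we have
\[\mu_\xi(x)\mu_\eta(x)\geq\frac{|N_{L/\Q}\det(\xi,\eta)|}{N(\xi)N(\eta)}\geq1,\]
so at most one line has $\mu_\xi(x)<1$. If there is none, put $\hat x=x$. Otherwise put $\hat x=xa$, where $a$ is the positive Hermitian matrix, in one fixed factor $\sigma$ of $G'$, that has $x_\sigma^{-1}\xi^\sigma$ as an eigenvector with eigenvalue $\mu_\xi(x)^{1/2}$. Then $\mu_\xi(\hat x)=1$, so $\hat x\in X_1$. The map $x\mapsto\hat x$ commutes with $\Gamma$. Define $s$ by requiring $s(x)^{-1}\hat x$ to lie in a fixed bounded Borel fundamental domain for $\Gamma$ in $X_1$. This gives (a).

In (b), the ratios $\mu_\xi(x_1)/\mu_\xi(x)$ are bounded above and below. If $x$ lies in a fixed $X_\delta$, the correcting matrices $a$ and $a_1$ are bounded. If some $\mu_\xi(x)$ is very small and the components in $G'$ agree, then $a$ and $a_1$ have the same eigenvectors and comparable eigenvalues. In both cases $\hat x^{-1}\hat x_1$ is bounded, and (b) follows because $\Gamma$ is discrete in $G\times G'$.

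In (c), the number $v(\xi)$ is nonzero, so
\[N(\xi)\leq|N_{K/\Q}v(\xi)|\leq C\prod_\sigma|x_\sigma^{-1}\xi^\sigma|^2\]
for a constant $C$. Thus $x\in X_{1/C}$. By (a), the integral form $s(x)^{-1}v$ is bounded at all infinite places.
\end{proof}

A \emph{pattern} is a family $\cD$ of closed round disks, any two disjoint or orthogonal, with no three pairwise orthogonal. It is a \emph{$\cV$-pattern} if its disks lie in $\cV$. No point lies in three disks of a pattern, so only finitely many disks exceed a given spherical diameter. Removing the open half-spaces over the disks from $\Hyp^3$ leaves a convex right-angled polyhedron $P(\cD)$. The \emph{nerve} of $\cD$ is the graph whose vertices are the disks and whose edges are the orthogonal pairs.

A \emph{necklace} is a finite pattern whose nerve is a cycle. Its union is an annulus, and the two complementary Jordan domains $U$ and $U^*$ are called \emph{opposite holes}. A hole determines its necklace, and its M\"obius stabilizer is finite. The \emph{type} of a hole is its orbit under $\PSL_2(\C)$. We say that $U$ is a \emph{hole of $\cD$} if its necklace is contained in $\cD$ and $U$ meets no disk of $\cD$. A nonempty finite pattern is \emph{complete} if every component of the complement of its union is one of its holes.

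We will use the following observation several times. If a disk $E$ forms a pattern together with a necklace to which it does not belong, then the part of $E$ outside the necklace is connected and nonempty, so $E$ meets exactly one of $U$ and $U^*$. A disk of this kind meeting $U$ is disjoint from one meeting $U^*$. Indeed, inside any disk of the necklace they cut off hyperbolic half-planes over disjoint arcs.

For $z\in\C$ and $a\in\C^\times$, let $g_{z,a}\in G$ represent the map $w\mapsto z+aw$.

\begin{lemma}\label{lem:frames}
For every stock $\cV$ and $\epsilon>0$ there are finite sets $\Sigma\subset\Gamma$ and $\cV_*\subset\cV$ with the following property. Let $\cD$ be a finite $\cV$-pattern and let $Z\subset\C$ be compact. For all small $h>0$, one can choose $\gamma(z,u)\in\Gamma$ within $\epsilon$ of $g_{z,hu}$, for $z\in Z$ and $|u|=1$, so that
\begin{enumerate}
\item[(a)] $\gamma(z,u)^{-1}\gamma(z_1,u_1)\in\Sigma$ whenever $|z-z_1|\leq10h$;
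\item[(b)] $\gamma(z,u)^{-1}D\in\cV_*$ whenever $D\in\cD$ and $\partial D$ passes within $10h$ of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in\cV$, let $v_0$ be a fixed representative of $\Gamma v$. Put
\[Y_v=\{y\in G':y^{-1}v\in Qv_0\},\]
where $Q\subset G'$ is a large compact path-connected set. Since stabilizers in $G'$ are connected, $Y_v$ is path-connected. By Witt's theorem, the orthogonal pairs from $\cV$ lie in finitely many $G'$-orbits. So we can choose $Q$, depending only on $\cV$, such that $Y_v\cap Y_w\neq\emptyset$ whenever $b(v,w)=0$. There is then a continuous map $y\colon S^2\to G'$ that sends the circle of each $v\in\cD$ into $Y_v$. Indeed, define it at the crossing points, extend it over the arcs between them, and use the simple connectivity of $G'$.

Let $Z_\xi$ be the set of $z\in Z$ with $\mu_\xi(g_{z,h},y(z))<1$. These sets are disjoint for distinct lines. If $\xi=(p,q)$, then up to factors depending only on $y(Z)$,
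\[\mu_\xi(g_{z,h},y(z))\asymp\frac{h^{-1}|p-zq|^2+h|q|^2}{|p|^2+|q|^2}\,\mu_\xi(1).\]
As $\mu_\xi(1)\geq1$, the diameter of $Z_\xi$ is $O(\sqrt h)$, uniformly in $\xi$. Modify $y$ on each $Z_\xi$ by making it constant, equal to one of its values there. Call the result $\tilde y$, and put $x_z=(g_{z,h},\tilde y(z))$. Then $\tilde y\to y$ uniformly on $Z$ as $h\to0$.

Suppose that $h$ is small and $|z-z_1|\leq10h$. Then $x_z^{-1}x_{z_1}$ lies in a universal compact set. Either $z$ and $z_1$ lie in the same $Z_\xi$, so that $\tilde y(z)=\tilde y(z_1)$, or $x_z\in X_\delta$ for a universal $\delta>0$. Also, if the circle of $v\in\cD$ passes within $10h$ of $z$, then $x_z^{-1}v$ is bounded in terms of $\cV$ alone. By Lemma~\ref{lem:section}, the elements $s(x_z)$ satisfy (a) and (b), and lie at bounded distance from $g_{z,h}$. Since $\Gamma$ is dense in $G$, we obtain $\gamma(z,u)$ by multiplying $s(x_z)$ on the right by an element of a fixed finite subset of $\Gamma$.
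\end{proof}

A \emph{chain} from a disk $D$ to a disk $D_1$ is a sequence of disks $E_1,\dots,E_m$, with $m\geq3$, such that consecutive terms of $D,E_1,\dots,E_m,D_1$ are orthogonal and there are no other intersections involving an $E_j$. We allow $D=D_1$.

\begin{lemma}\label{lem:chains}
Every finite set of admissible disks lies in a stock $\cV$ with the following property. Let $D$ and $D_1$ belong to a $\cV$-pattern. Let $\alpha$ be a smooth simple arc from $\partial D$ to $\partial D_1$, transverse to them and otherwise disjoint from $D\cup D_1$, whose endpoints are not crossing points of these circles. Then every neighborhood of $\alpha$ contains a chain of disks of $\cV$ from $D$ to $D_1$.
\end{lemma}

\begin{proof}
We first observe that if the two ends of a chain are replaced by nearby admissible disks, then the chain can be replaced by a nearby admissible chain. Let $w_0$ and $w_{m+1}$ be the forms of the new ends. Choose successively $w_j\in w_{j-1}^\perp$ for $j<m$, and then $w_m\in\{w_{m-1},w_{m+1}\}^\perp$, each defined over $K$ and close to the original form. After scaling, $w_j$ is admissible provided that $f(w_j)$ has odd valuation at a prime inert in $L$. For $j<m$ this can be arranged by weak approximation, since the ternary space $w_{j-1}^\perp$ is isotropic at almost all primes.

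To arrange it for $j=m$, choose a further inert prime $\mathfrak q$ and a vector $u\in w_{m+1}^\perp\otimes K_{\mathfrak q}$ with $f(u)$ of odd valuation. When choosing $w_{m-1}$, take it $\mathfrak q$-adically close to a vector that is orthogonal to $w_{m-2}$ and $u$ and is not a multiple of $w_{m+1}$. Then $w_m$ can be taken $\mathfrak q$-adically close to $u$.

Now fix an admissible disk $D_0$ centered at $0$, of radius less than $1/20$, and let $\tau(z)=z+1$. Using disks with real centers and radii less than $1/20$, choose three model chains: from $D_0$ to $\tau D_0$, from $\{\operatorname{Re}z\leq-1\}$ to $D_0$, and from $D_0$ to $\{\operatorname{Re}z\geq1\}$. Consecutive integer translates of these models concatenate to chains, and so do small perturbations of them. Let $\cV_0$ be a stock containing $D_0$ and the given disks, and apply Lemma~\ref{lem:frames} to $\cV_0$ with $\epsilon$ small. For each $\sigma\in\Sigma$ close to $\tau$, fix an admissible chain from $D_0$ to $\sigma D_0$ close to the first model. For each disk of $\cV_*$ close to one of the two half-planes, fix an admissible chain close to the corresponding model. Let $\cV$ be the smallest stock containing $\cV_0$ and these finitely many chains.

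Suppose first that $D,D_1\in\cV_0$. We may assume that $\alpha$ avoids $\infty$ and meets both circles orthogonally. Parametrize it by arc length on $[0,nh]$, with $n$ large. For $0<k<n$, put $\gamma_k=\gamma(\alpha(kh),\dot\alpha(kh))$. Then $\gamma_k^{-1}\gamma_{k+1}\in\Sigma$ is close to $\tau$, and $\gamma_1^{-1}D$ and $\gamma_{n-1}^{-1}D_1$ are disks of $\cV_*$ close to the two half-planes. Translates of the fixed chains therefore join $D,\gamma_1D_0,\dots,\gamma_{n-1}D_0,D_1$ in succession. Neighboring pieces have no unwanted intersections, since they are close to the models. There are no other intersections, since the $k$-th piece lies within $h/4$ of $\alpha([kh,(k+1)h])$.

In general, each circle of $\cV$ is joined to a circle of $\cV_0$ by a sequence of successively orthogonal circles of $\cV$. We induct on the sum of the least lengths of such sequences for $\partial D$ and $\partial D_1$. If, say, $D\notin\cV_0$, let $E\in\cV$ be orthogonal to $D$ and have a shorter sequence. The stabilizer of $D$ in $\Gamma$ moves $E$ to an arbitrarily small disk $E_1$, arbitrarily near the initial point of $\alpha$. Reroute $\alpha$ to start on $\partial E_1\smallsetminus D$, and apply the inductive hypothesis to $E_1$ and $D_1$ with a thinner neighborhood.
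\end{proof}

From now on $\cV$ is a stock as in Lemma~\ref{lem:chains}.

\begin{lemma}\label{lem:capping}
Given finite sets $\Sigma\subset\Gamma$ and $\cV_*\subset\cV$, there are a finite set $\Pi$ of types and a constant $c$ with the following property. Let $\cD$ be a $\cV$-pattern preserved by a subgroup $\Delta<\Gamma$, and let $\Phi\subset\Gamma$ be a union of $k$ cosets $\Delta\gamma$ such that
\begin{enumerate}
\item[(a)] if $\gamma,\gamma_1\in\Phi$ are distinct and $\gamma\DD_3$ meets $\gamma_1\DD_3$, then $\gamma^{-1}\gamma_1\in\Sigma$ and $\Delta\gamma\neq\Delta\gamma_1$;
\item[(b)] for $\gamma\in\Phi$, every disk of $\cD$ meeting $\gamma\DD_3$ belongs to $\gamma\cV_*$.
\end{enumerate}
Then one can enlarge $\cD$ to a $\Delta$-invariant $\cV$-pattern, by adding disks each contained in some $\gamma\DD_3$, so that every complementary component meeting some $\gamma\DD_1$ is a hole with type in $\Pi$. These holes lie in the sets $\gamma\DD_3$ and form at most $ck$ orbits under $\Delta$.
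\end{lemma}

\begin{proof}
Suppose that we are given finitely many disks forming a $\cV$-pattern. Take a generic circle $|z|=\rho$ with $1<\rho<3$. If it meets none of the disks, add a small disk of $\cV$ meeting it. Replace each of its arcs outside the disks by a thin chain in $\DD_3$. Afterwards, every complementary component meeting $\DD_1$ is relatively compact in $\DD_3$. Fix one such enlargement for each finite pattern.

By (a), we can color the cosets in $\Phi$ with $|\Sigma|+1$ colors so that the sets $\gamma\DD_3$ of any one color are disjoint. One color at a time, apply the fixed enlargement, translated by $\gamma$, to the disks currently meeting $\gamma\DD_3$. This procedure is $\Delta$-equivariant. By induction on the number of colors used, the disks meeting $\gamma\DD_3$, when translated by $\gamma^{-1}$, lie in a finite set depending only on $\Sigma$ and $\cV_*$. At the end, every complementary component $O$ meeting some $\gamma\DD_1$ is relatively compact in $\gamma\DD_3$. In particular it has trivial stabilizer in $\Delta$.

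It remains to subdivide these components. The closure of $O$ is a compact surface with corners. Triangulate it, with the corners among the vertices, and take the dual graph, including the edges from barycenters to midpoints of boundary edges. Each dual cell is a closed disk that meets $\partial O$ in at most one arc, and this arc contains at most one corner. Replace the barycenters by small disks of $\cV$ and the edges by thin chains. Each resulting component of $O$ is surrounded by a cycle of disks that has no chords, since it contains at most two old disks and these are consecutive. It is therefore a hole. Disks added to different components are disjoint, as in the observation on necklaces above. Only finitely many local patterns and components occur up to translation by $\Gamma$, so we can fix one subdivision for each of them and apply these equivariantly.
\end{proof}

A \emph{block} $\cB$ consists of a nonempty $\cV$-pattern $\cD$, a discrete free group $\Delta<\PSL_2(\C)$ preserving it, and a $\Delta$-invariant set of holes of $\cD$, subject to one condition. The group $\Delta$ must act properly and cocompactly on the union $P^+$ of $P(\cD)$ and the closures of these holes. Then $P^+/\Delta$ is a compact $3$-manifold, and the holes form finitely many orbits. A complete $\cV$-pattern, with the trivial group, is a block.

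Let $V$ be the $\Q$-vector space generated by the types $[U]$ of holes of $\cV$-necklaces, subject to the relations $[U]+[U^*]=0$. For a block $\cB$, let $[\cB]\in V$ be the sum of the types of its holes, counting one from each orbit. Let $\cC\subset V$ be the set of nonnegative rational combinations of the vectors $[\cB]$. Our goal is to show that $\cC$ is a linear subspace.

\begin{lemma}\label{lem:finite}
Every nonempty finite $\cV$-pattern is contained in a complete one. Moreover, $V=V_0+\cC$ for a finite-dimensional subspace $V_0$.
\end{lemma}

\begin{proof}
After applying an element of $\Gamma$, we may assume that $\infty$ is interior to a disk of the pattern. Let $Z$ be the closure of the complement of the disks. Apply Lemma~\ref{lem:frames} with $\epsilon$ so small that $\gamma=\gamma(z,1)$ satisfies $z+\DD_{h/2}\subset\gamma\DD_1$ and $\gamma\DD_3\subset z+\DD_{4h}$. Finitely many of the sets $\gamma\DD_1$ cover $Z$. Lemma~\ref{lem:capping}, with $\Delta$ trivial, now completes the pattern. The types of the holes lie in a finite set that depends only on $\cV$. Let $V_0$ be its span.

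Given a hole $U$, complete its necklace in this way and delete the disks meeting $U^*$. The result is a complete pattern, which shows that $-[U]=[U^*]\in V_0+\cC$. The same applies to $U^*$.
\end{proof}

\begin{lemma}\label{lem:handlebody}
If a linear map $F\colon V\to\R$ vanishes on $[T]$ for every complete $\cV$-pattern $T$, then it vanishes on $\cC$.
\end{lemma}

\begin{proof}
Each hole $U$ determines an oriented cycle $\partial U$ in the nerve of its necklace. If $T$ is complete, the first homology of its nerve is generated by the cycles of its holes, with the single relation that their sum is zero. So $F$ induces a homomorphism on this homology group. If $U$ is a hole of any necklace in $T$, this homomorphism sends $\partial U$ to $F[U]$. To see this, apply the hypothesis to the complete pattern obtained by deleting from $T$ the disks meeting $U^*$.

Now let $\cB$ be a block, with pattern $\cD$ and group $\Delta$. Every finite part of $\cD$ can be completed, and the homology of a graph is generated by its chordless cycles. Hence there is a unique homomorphism $\tilde F$ from the first homology of the nerve of $\cD$ to $\R$ with $\tilde F(\partial U)=F[U]$ for every hole $U$ of every necklace in $\cD$. By uniqueness it is $\Delta$-invariant. A loop in the union of the faces of $P^+$ determines a closed walk in the nerve, so $\tilde F$ can be evaluated on it.

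The manifold $P^+/\Delta$ is compact, orientable and irreducible, with free fundamental group, so it is a handlebody. Cut it into a ball along meridian disks that avoid the holes, and lift the ball to $P^+$. The part of its boundary lying in the faces is a planar surface. The boundary of this surface consists of the boundaries of the holes, one from each orbit, and of pairs of oppositely oriented $\Delta$-translates of meridians. Applying $\tilde F$ gives $F[\cB]=0$.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $T$ be a complete $\cV$-pattern, and let $B_T$ be a sufficiently large open ball about $o$. Let $\cB$ be a block, with pattern $\cD$ and group $\Delta$. Suppose that $\gamma_1,\dots,\gamma_k\in\Gamma$ satisfy $P(\cD)\cap\gamma_jB_T=\gamma_j(P(T)\cap B_T)$, and that the balls $\delta\gamma_jB_T$, for $\delta\in\Delta$ and $1\leq j\leq k$, are pairwise disjoint. Then $[\cB]-k[T]\in\cC$.
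\end{lemma}

\begin{proof}
The holes $U$ of $T$ have disjoint closures. Cut off small disjoint neighborhoods of these closures from $P(T)$ by compact properly embedded disks $S_U$. This leaves a compact central piece, which we take $B_T$ to contain. On the neighborhood of $\overline U$, and near $S_U$, the polyhedron $P(T)$ agrees with the polyhedron of the necklace of $U$. Let $P_U$ be the part of the latter polyhedron on the side of $S_U$ facing $U^*$, together with $\overline{U^*}$.

Remove the $k$ copies of the central piece from $P^+/\Delta$, and attach a copy of $P_U$ along each copy of $S_U$. The result is compact, and its non-ideal part is a complete hyperbolic manifold with totally geodesic faces meeting at right angles. Each component is locally convex, so its universal cover develops isometrically onto a convex polyhedron. Its holonomy group is a subgroup of $\Delta$. Each of its faces meets the part retained from $P^+/\Delta$, so the polyhedron is $P(\cD_1)$ for some $\cD_1\subset\cD$. Thus each component is a block. Their holes are those of $\cB$ together with $k$ copies of each $U^*$.
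\end{proof}

The next proposition is the main step.

\begin{proposition}\label{prop:main}
If a linear map $F\colon V\to\R$ is nonnegative on $\cC$, then $F[T]=0$ for every complete $\cV$-pattern $T$.
\end{proposition}

\begin{proof}
Let $v_1,\dots,v_q$ be forms for the disks of $T$. Choose $B_T$ as in Lemma~\ref{lem:surgery}, of radius $r_T\geq1$ and meeting all the planes of $T$. We carry out a construction for each large integer $n$. Throughout, \emph{constant} and \emph{bounded} mean independently of $n$.

\smallskip\noindent\emph{Step 1: copies of $T$.}
Let $W$ be a small relatively compact open neighborhood of $1$ in $G'$. For $y\in G'$, put $S(y)=\{\gamma\in\Gamma:\gamma'\in yW\}$. For $\gamma\in S(y)$, call $\gamma v_i$, and also its plane, a \emph{wall of index $i$} for $y$. If $w,w_1$ are walls of indices $i,j$ for the same $y$, then $b(w,w_1)-b(v_i,v_j)\in\cO_K$ is very small at every nonidentity embedding of $K$. It is therefore zero or very large. So we can fix $W$ such that
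\begin{equation}\label{eq:walls}
b(w,w_1)=b(v_i,v_j)\quad\text{whenever the two planes are within distance }4r_T.
\end{equation}
If $i=j$ in \eqref{eq:walls}, then $w-w_1$ is isotropic and orthogonal to $w$, so $w=w_1$ by admissibility. Hence, for $\gamma\in S(y)$, the only walls meeting $\gamma B_T$ are $\gamma v_1,\dots,\gamma v_q$. If $\gamma B_T$ meets $\gamma_1B_T$ with $\gamma_1\in S(y)$, then $\gamma^{-1}\gamma_1$ lies in the finite group fixing every $v_i$. After shrinking $W$, it follows that the balls $\gamma B_T$, $\gamma\in S(y)$, are pairwise disjoint.

\smallskip\noindent\emph{Step 2: Schottky groups with large convex cores.}
Let $\FF$ be the free group of rank two, and let $\rho_\infty\colon\FF\to G$ be the fiber group of the figure-eight knot complement. It is discrete, with limit set $S^2$. By the density theorem \cite{NS,Ohshika}, every discrete faithful representation of $\FF$ is an algebraic limit of faithful convex cocompact ones. Let $\rho_n\to\rho_\infty$ be such a sequence, and let $A_n$ be the volume of the convex core of $M_n=\rho_n(\FF)\backslash\Hyp^3$.

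We claim that $A_n\to\infty$. Otherwise, pass to a subsequence along which $A_n$ is bounded and $M_n$ has a geometric limit $M_\infty$. The limit sets converge to $S^2$, so each compact subset of $M_\infty$ embeds almost isometrically in the convex core of $M_n$ for large $n$. Thus $M_\infty$ has finite volume. Truncate its cusps far out and embed the remainder in $M_n$. The boundary tori lie in Margulis tubes, and the union of the image with these tubes is compact and open. So $M_n$ is compact, which is absurd.

\smallskip\noindent\emph{Step 3: a periodic model.}
Fix a large $n$. We will use parameters $d$ and $R$, chosen large in terms of $n$, in that order. Let $Y\subset G$ be a relatively compact Borel fundamental domain for $\rho_n(\FF)$ acting on the set of $g$ such that $go$ lies in the convex hull of its limit set. To $x=(g,y)$ and $t\in\FF$ we attach the following data, denoted $\fa_t(x)$:
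\begin{itemize}
\item the element $\gamma_t=s(g\rho_n(t),y)$, and the point $p_t=\gamma_to$;
\item the set $\Phi_t=\{s(g\rho_n(t)\theta,y):\theta\in\Theta\}$, where $\Theta\subset G$ is a finite set such that every $\varphi\in G$ with $\varphi o$ within $d$ of $p_t$ is at bounded distance from $\Phi_t$;
\item the set $\cW_t$ of walls for $y$ within $3d$ of $p_t$, with their indices;
\item the set $S_t=S(y)\cap g\rho_n(t)Y$.
\end{itemize}
Such a $\Theta$ exists, independently of $x$ and $t$, by Lemma~\ref{lem:section}(a). The \emph{label} $(\gamma_1^{-1}\fa_u(x))_{|u|\leq R}$ is a measurable function on $\Gamma\backslash(G\times G')$. It takes finitely many values by Lemma~\ref{lem:section}. For the sets $S_u$, note that if $S_u\neq\emptyset$ then $(g\rho_n(u),y)$ is within a fixed compact set of a point of $\Gamma$, and so lies in a fixed $X_\delta$. By unfolding, the mean of $|S_1|$ for the Haar probability measure is $2\kappa A_n$, where $\kappa>0$ is a constant.

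The group $\FF$ acts on $\Gamma\backslash(G\times G')$ on the right through $\rho_n$, preserving the measure. We follow \cite[\S2]{Bowen}. Consider the probabilities of the labels, and, for each of the two generators $e$, the probabilities of the pairs of labels at $x$ and $xe$. They solve a finite system of homogeneous linear equations with integer coefficients. Approximate them by a rational solution with the same support, and clear denominators. Take a finite set with the resulting number of points of each label, and let each generator act by a permutation realizing the resulting numbers of pairs. On some orbit of this action, of size $m$ say, the average of $|S_1|$ is at least $\kappa A_n$.

Multiplying the elements $\gamma_1^{-1}\gamma_e$ recorded in the labels along this orbit, we obtain data $\fa_t=(\gamma_t,\Phi_t,\cW_t,S_t)$, for $t\in\FF$, with these properties:
\begin{enumerate}
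\item[(P1)] on each ball of radius $R$ in the Cayley tree of $\FF$, they agree with the data of some $x\in G\times G'$;
\item[(P2)] there are a subgroup $\FF_0$ of index $m$ and a homomorphism $\rho\colon\FF_0\to\Gamma$ with $\fa_{ut}=\rho(u)\fa_t$ for $u\in\FF_0$;
\item[(P3)] $\sum_{t\in\FF_0\backslash\FF}|S_t|\geq\kappa A_nm$.
\end{enumerate}
Property (P1) follows by induction on the distance from the center of the ball, because adjacent labels always come from a common $x$. From now on the notation refers to these periodic data. Properties (P1)--(P3) persist when $\FF_0$ is replaced by a finite-index subgroup.

\smallskip\noindent\emph{Step 4: the geometry of the model.}
By (P1) and Lemma~\ref{lem:section}(a), on each ball of radius $R$ the map $t\mapsto p_t$ is at bounded distance from an isometric copy of the orbit map of $\rho_n$. By the local-to-global principle for quasigeodesics, for large $R$ it is a quasi-isometric embedding, with parameters depending only on $n$. So $\rho$ is faithful and $\Delta=\rho(\FF_0)$ is convex cocompact. Let $\Lambda$ be its limit set, $H$ the convex hull of $\Lambda$, and $\Omega=S^2\smallsetminus\Lambda$. The surface $\Omega/\Delta$ has genus $m+1$, and hence Poincar\'e area $4\pi m$.

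There is a number $\ell$, depending only on $n$, such that $H$ lies within $\ell$ of the points $p_t$, and each segment $[p_t,p_{t_1}]$ is at Hausdorff distance at most $\ell$ from $\{p_u:u\in[t,t_1]\}$. We take $d$ larger than $\ell+2$ and than $\ell$ plus the constants occurring below. We also take it so large that $\gamma B_T$ lies within $d$ of $p_t$ for all $\gamma\in S_t$.

We need three estimates that are uniform in $n$. First, adjacent vertices have images $p_t$ at bounded distance, since $\rho_n$ converges. Second, each $p_t$ sees three points of $\Lambda$ whose mutual visual angles are bounded below. To see this, fix a rank-two subgroup $\FF_*<\FF$ on which $\rho_\infty$ is convex cocompact. For large $n$, the orbit maps of $\rho_n|_{\FF_*}$ are uniform quasi-isometric embeddings. By the local-to-global principle, so are the maps $u\mapsto p_{tu}$ on $\FF_*$, and three ends of $\FF_*$ give the required points. In particular each $p_t$ is at bounded distance from $H$.

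Third, for large $R$, the set $Yo$ lies within distance $1$ of the convex hull of $\{\rho_n(u)o:|u|\leq R\}$. So by (P1), if $\gamma\in S_t$, then $\gamma o$ is at bounded distance from the convex hull of the points $p_{tu}$, and hence from $H$. Fix a constant $r$ such that all the balls $\gamma B_T$, $\gamma\in S_t$, lie in the $r$-neighborhood $H_r$ of $H$.

\smallskip\noindent\emph{Step 5: the walls of the model.}
Suppose that a wall of $\cW_t$ passes within $2d$ of both $p_t$ and $p_{t_1}$. By convexity it passes within $3d$ of $p_u$ for every $u\in[t,t_1]$. Applying (P1) to each edge of $[t,t_1]$, we find that it belongs to $\cW_{t_1}$.

Call a wall \emph{retained} if it meets $H_r$ and, for some $t$, belongs to $\cW_t$ and passes within $d$ of $p_t$. Suppose that two retained walls, with corresponding vertices $t$ and $t_1$, are within distance $1$ of each other. By thinness of triangles, $[p_t,p_{t_1}]$ lies within $d+2$ of their union, so one of its points is within $d+2$ of both. Some $p_u$ is then within $2d$ of both. Thus both belong to $\cW_u$, and they satisfy \eqref{eq:walls}. It follows that the retained walls form a $\Delta$-invariant locally finite family of planes, any two of which are orthogonal or at positive distance. No three are pairwise orthogonal, since their indices would give three such disks in $T$.

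Likewise, for $\gamma\in S_t$, any retained wall meeting $\gamma B_T$ belongs to $\cW_t$. So the retained walls meeting $\gamma B_T$ are exactly the $\gamma v_i$. The balls $\gamma B_T$ belonging to distinct pairs $(t,\gamma)$ are disjoint. Indeed, for large $R$, two that meet have vertices within distance $R$ in the tree, so (P1) and Step 1 apply.

\smallskip\noindent\emph{Step 6: covering $\Omega$.}
Fix a constant $a\geq10$ such that the half-space over $\DD_5$ is at distance more than $r$ from the complement of the half-space over $\DD_a$. Call $\varphi\in G$ a \emph{chart} if $\varphi^{-1}\Lambda$ contains $\infty$ and has Euclidean distance exactly $a$ from $0$. Every point of $\Omega$ is $\varphi(0)$ for some chart. For a chart $\varphi$, the point $\varphi o$ is at bounded distance from $H$, and the half-space over $\varphi\DD_5$ misses $H_r$.

If $\varphi\DD_5$ meets $\varphi_1\DD_5$ for two charts, then $\varphi^{-1}\varphi_1$ is bounded. Indeed, this map and its inverse are holomorphic on $\DD_a$ and each omits a point of modulus $a$ there, so Koebe's theorem bounds the derivative above and below at a common point. We can therefore fix a constant $\eta\in(0,1)$ such that $\varphi_1(0)\in\varphi\DD_{1/2}$ whenever $\varphi\DD_\eta$ meets $\varphi_1\DD_\eta$.

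The Poincar\'e area of $\varphi\DD_\eta$ in $\Omega$ is bounded below. To see this, choose $z_0\in\varphi^{-1}\Lambda$ with $|z_0|=a$. The points $\varphi^{-1}p_t$ accumulate at $z_0$ and at $\infty$, and are connected by bounded steps. So one of them has Euclidean distance from $z_0$ bounded above and below. From that point, a small disk about $z_0$ and the exterior of a large one both have small visual diameter. The second estimate of Step 4 therefore gives $z_1\in\varphi^{-1}\Lambda$ with $|z_1-z_0|$ bounded above and below. Now compare with the Poincar\'e metric of $\C\smallsetminus\{z_0,z_1\}$.

Only finitely many conjugacy classes of $\Delta$ have translation length below a given bound. By residual finiteness we may thus shrink $\FF_0$ so that, for every chart, $\varphi\DD_5$ is disjoint from its other $\Delta$-translates. Take a maximal $\Delta$-invariant family of charts for which the disks $\varphi\DD_\eta$ are disjoint. It consists of $O(m)$ orbits, and the disks $\varphi\DD_{1/2}$ cover $\Omega$.

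For each chart $\varphi$ of the family, working equivariantly, choose $t$ with $p_t$ within $d$ of $\varphi o$, and an element of $\Phi_t$ at bounded distance from $\varphi$. Multiply it on the right by an element of a fixed finite subset of $\Gamma$ to obtain $\gamma\in\Gamma$ with
\[\varphi\DD_{1/2}\subset\gamma\DD_1,\qquad\gamma\DD_3\subset\varphi\DD_4.\]
Let $\Phi$ be the set of these $\gamma$. If $\gamma\DD_3$ meets $\gamma_1\DD_3$, the two charts are at bounded distance and their vertices are within distance $R$. By (P1) and Lemma~\ref{lem:section}(b), the element $\gamma^{-1}\gamma_1$ lies in a finite set $\Sigma$ independent of $n$.

Suppose next that the circle of a retained wall $w$ meets $\gamma\DD_3$. Its plane meets $H_r$, so it is not contained in the half-space over $\varphi\DD_5$, and therefore passes at bounded distance from $\varphi o$. By Step 5 it belongs to $\cW_t$. By (P1) and Lemma~\ref{lem:section}(c), the forms $\pm\gamma^{-1}w$ lie in a finite set $\cV_*$ independent of $n$.

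\smallskip\noindent\emph{Step 7: counting holes.}
The retained walls cut $\Hyp^3$ into convex polyhedra. This decomposition is locally finite in $\Hyp^3\cup\Omega$, on which $\Delta$ acts cocompactly. Consider the polyhedra $P$ that contain a set $\gamma(P(T)\cap B_T)$ with $\gamma\in S_t$ for some $t$. Each is $P(\cD_P)$ for a $\cV$-pattern $\cD_P$. Its stabilizer $\Delta_P$ is free and acts cocompactly on its closure in $\Hyp^3\cup\Omega$.

Apply Lemma~\ref{lem:capping} to $\cD_P$, to $\Delta_P$, and to the set of $\gamma\in\Phi$ for which $\gamma\DD_1$ meets the closure of $P$. The closure of the resulting polyhedron in $\Hyp^3\cup\Omega$ is obtained by adding the closures of the resulting holes. So we obtain a block $\cB_P$. Each $\gamma\in\Phi$ is used for a bounded number of polyhedra, since a bounded number of circles meet $\gamma\DD_3$. Thus, as $P$ runs over representatives of the $\Delta$-orbits, these blocks have $O(m)$ orbits of holes in total, with types in a finite set independent of $n$. Therefore $\sum_PF[\cB_P]\leq Cm$ for a constant $C$.

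The added half-spaces miss $H_r$, so they do not disturb the copies of $P(T)\cap B_T$. By (P3) and Lemma~\ref{lem:surgery}, there is $k\geq\kappa A_nm$ with $\sum_P[\cB_P]-k[T]\in\cC$. Hence
\[0\leq F[T]\leq\frac{C}{\kappa A_n}.\]
Letting $n\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schottky}]
Necessity follows from the algebraicity of cocompact lattices, recalled above. For sufficiency, choose $K$ so that the generators $\delta_i$ lift to $\SL_2(L)$. We may take the curves $\partial J_i^+$ to be smooth. By Lemma~\ref{lem:chains}, there is a necklace of admissible disks running once around $\partial J_i^+$ in an arbitrarily thin neighborhood. Its image under $\delta_i$ is a necklace of admissible disks along $\partial J_i^-$, and we may take these $2k$ necklaces to be disjoint. Their inner holes $U_i^\pm$ satisfy $\delta_iU_i^+=(U_i^-)^*$.

Now let $\cV$ be a stock as in Lemma~\ref{lem:chains} that contains all these necklaces. Complete their union by Lemma~\ref{lem:finite}, and delete the disks meeting any $U_i^\pm$. This gives a complete pattern $T$ having every $U_i^\pm$ as a hole.

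We claim that $\cC$ is a subspace of $V$. Put $\cC_0=\cC\cap V_0$, and let $F\colon V_0\to\R$ be linear and nonnegative on $\cC_0$. Since $V=V_0+\cC$, the M.~Riesz extension theorem, applied over $\Q$, extends $F$ to a linear map on $V$ that is nonnegative on $\cC$. By Proposition~\ref{prop:main} and Lemma~\ref{lem:handlebody}, it vanishes on $\cC$. As $V_0$ is finite-dimensional, the real convex cone spanned by $\cC_0$ is therefore a subspace. A rational vector that is a nonnegative real combination of rational vectors is also a nonnegative rational combination of them, so $\cC_0=-\cC_0$. Given $c\in\cC$, write $-c=v+c_1$ with $v\in V_0$ and $c_1\in\cC$. Then $-v=c+c_1\in\cC_0$, so $v\in\cC_0$ and $-c\in\cC$. This proves the claim.

In particular, there is a finite list of blocks, with repetitions and including $T$, whose vectors sum to zero. Discard the blocks that consist of a single necklace, as they contribute zero. After doubling the list, we can match the orbits of holes in pairs of opposite types. We may require that $U_i^+$ be matched with $U_i^-$ in one copy of $T$. For each pair, choose a M\"obius transformation carrying a representative of one hole to the opposite of a representative of the other, and choose $\delta_i$ for the pair $U_i^\pm$.

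The matching defines a finite graph of groups, whose vertex groups are the groups of the blocks and whose edge groups are trivial. Keep the component containing our copy of $T$, and let $\pi$ be its fundamental group based there. The chosen transformations define a homomorphism $\psi\colon\pi\to\PSL_2(\C)$ whose image contains every $\delta_i$. They also attach, equivariantly, a M\"obius copy of a block to each vertex of the Bass--Serre tree. The directed edges $e$ leaving a vertex correspond to the holes $U_e$ of its block, and reversing $e$ replaces $U_e$ by $U_e^*$. By the observation on necklaces and induction over finite subtrees, the union $\cD$ of all the attached patterns is a pattern. Along a path without backtracking the holes $U_e$ decrease, and they do so strictly because no block is a single necklace.

We show that $\psi(\pi)$ acts cocompactly on $P(\cD)$. Choose continuous functions $\chi_e$ on $\Hyp^3\cup S^2$, equivariantly, so that $\chi_e=1$ on $\overline{U_e}$ and reversing $e$ changes the sign of $\chi_e$. For a given vertex, consider the points of the space $P^+$ of its block at which $\chi_e\leq0$ for all edges $e$ leaving that vertex. They form a closed subset that lies in $\Hyp^3$ and is compact modulo the vertex group. It suffices to show that every $p\in P(\cD)$ lies in one of these sets.

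If not, there is a ray $e_1,e_2,\dots$ without backtracking such that $\chi_{e_j}(p)>0$ for all $j$. Along a subsequence, the edges $e_j$ lie in the orbit of a single edge $e$. Put $U=U_e$, so that $U_{e_j}=g_jU$ and $\chi_e(g_j^{-1}p)>0$ for some $g_j\in\psi(\pi)$. The holes $g_jU$ are distinct, and $\cD$ has only finitely many disks exceeding a given diameter. Hence $g_j\to\infty$. The points $g_j^{-1}p$ lie in the polyhedron of the necklace of $U$, so a subsequence converges to a point $\zeta$ of $\overline U\cup\overline{U^*}$. Since $\chi_e(\zeta)\geq0$, we have $\zeta\in\overline U$. Along a further subsequence, $g_j^{-1}$ converges to $\zeta$ on the complement of one point of $S^2$. This is impossible, because $g_j^{-1}$ maps the open set $U_{e_1}^*$ into $U^*$, whose closure is disjoint from $\overline U$.

Finally, by Poincar\'e's polyhedron theorem, the reflections in the faces of the right-angled polyhedron $P(\cD)$ generate a discrete group with fundamental domain $P(\cD)$. This group is normalized by $\psi(\pi)$. The group $\psi(\pi)$ is itself discrete, since it preserves a locally finite family of planes that includes the planes of a necklace. Together they generate a discrete cocompact group of isometries of $\Hyp^3$. Its orientation-preserving subgroup contains $\delta_1,\dots,\delta_k$.
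\end{proof}

\begin{remark}\label{rem:higher}
We do not know whether Theorem~\ref{thm:systoles} holds for any $n\geq4$. Suppose that a finite-index subgroup of $\pi_1(M)$ lies in the group of $k$-points of an orthogonal group, where $k$ is totally real and every conjugate of the form is definite or Lorentzian. This is the case for arithmetic manifolds of simplest type and for those obtained from them by hybridization or inbreeding; see \cite{EM}. Then some positive power of $e^{\sys(M)}$ has all its Galois conjugates real or of modulus one. The real root $\lambda$ of $x^3-x-1$ has no such power, so none of these manifolds has systole $\log\lambda$. Kolpakov \cite{Kolpakov} recently exhibited hyperbolic $4$-manifolds whose trace fields are not totally real, but they are noncompact.
\end{remark}

We close with two questions left open in dimension $3$. Does Theorem~\ref{thm:schottky} hold for all convex cocompact Kleinian groups? Freeness of the groups in our blocks is used in Lemma~\ref{lem:handlebody}. And can one prescribe the invariant trace field exactly, as Neumann's conjecture asks? Our lattices are normalized by reflections, so their invariant trace fields are stable under complex conjugation, and the general case would require a different construction.

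\end{document}
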